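# Entropy of surface diffeomorphisms changes only through homoclinic tangencies and period-doubling cascades

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that topological entropy is constant along every path of $C^{1+\alpha}$ surface diffeomorphisms that has no homoclinic tangency. Hence, for every $r>1$, the boundary of chaos lies in the $C^r$ closure of the set of diffeomorphisms with a tangency. In general this was known only for $C^1$ approximation. We also prove that every path of $C^\infty$ surface diffeomorphisms with non-constant entropy has infinitely many period-doubling cascades. Their number grows with the period at an exponential rate at least equal to the largest entropy on the path. Neither theorem assumes genericity, hyperbolicity or finiteness of the set of attractors.

## 1. Introduction

Let $M$ be a closed connected surface, and let $h(f)$ denote topological entropy. What must happen in a family $(f_t)$ of diffeomorphisms of $M$ when chaos is created, or when its amount changes? The two classical candidates are period-doubling cascades and homoclinic tangencies.

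### Previous results

**Cascades.** Yorke and Alligood [YA] and Franks [F] proved that cascades occur when a horseshoe forms in an isolated region. Sander and Yorke [SY1, SY2] allowed the horseshoe to form in any way. They obtain infinitely many cascades for a generic family under hypotheses at both ends:

- $f_0$ has finitely many saddles;
- $f_1$ has infinitely many nonflip saddles, only hyperbolic periodic orbits, and *finitely many sinks and sources*.

As they point out, the last hypothesis is impractical to verify, and it fails on locally residual sets by Newhouse's theorem.

Crovisier, Pujals and Tresser [CPT] proved that mildly dissipative diffeomorphisms of the disc on the boundary of zero entropy have doubling cascades. This class includes the Hénon maps with Jacobian of modulus less than $1/4$.

**Tangencies.** Palis conjectured that every surface diffeomorphism is a $C^r$ limit of hyperbolic diffeomorphisms or of diffeomorphisms with a homoclinic tangency. Pujals and Sambarino proved this for $r=1$ [PS1]. They also proved that a $C^\infty$ diffeomorphism at which entropy is not locally constant is a $C^1$ limit of diffeomorphisms with tangencies [PS2]; see [BT] for the converse question. Their perturbations are small only in the $C^1$ topology, and give no information about a prescribed family. For real polynomial diffeomorphisms of maximal entropy, Bedford and Smillie [BS] showed that failure of hyperbolicity implies a tangency.

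### New results

**Theorem A.** *Let $(f_t)_{t\in[0,1]}$ be a path of diffeomorphisms of $M$, continuous in the $C^1$ topology. Suppose each $f_t$ is $C^{1+\alpha}$ for some $\alpha>0$. If $h(f_0)\ne h(f_1)$, then some $f_t$ has a homoclinic tangency.*

Since $\mathrm{Diff}^r(M)$ is locally path connected, we obtain the following.

**Corollary 1.** *Let $1<r\le\infty$. If entropy is not locally constant at $f\in\mathrm{Diff}^r(M)$, then $f$ is a $C^r$ limit of diffeomorphisms with a homoclinic tangency. This applies to every $f$ in the boundary of $\{h=0\}$.*

Theorem A involves no perturbation, so the same conclusion holds inside any locally path connected class of such diffeomorphisms.

In a residual set of $C^\infty$ one-parameter families, every homoclinic tangency is quadratic, unfolds generically, and belongs to a non-resonant saddle. The theorems of Newhouse and Robinson [N1, R] and of Mora and Viana [MV], applied to $f_t$ or $f_t^{-1}$, then give:

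**Corollary 2.** *For a residual set of $C^\infty$ families, every open parameter interval on which entropy is not constant contains*

- *a subinterval in which a residual set of parameters have infinitely many sinks or sources, and*
- *a set of parameters of positive measure with Hénon-like strange attractors or repellers.*

To state the second theorem, consider the space of pairs $(t,O)$, where $O$ is a periodic orbit of $f_t$, with the Hausdorff metric. "Period" means least period. A saddle is a *flip saddle* if its unstable multiplier is negative.

In a non-generic family the periodic orbits need not form curves, so we use a definition in the spirit of [F]. A *topological cascade of period $n$* is a union of compact connected sets $Y_0\subset Y_1\subset\cdots$ in this space such that, for every $j$, the periods occurring in $Y_j$ are exactly $n,2n,\dots,2^jn$, and $Y_j$ contains a flip saddle of period $2^jn$.

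**Theorem B.** *Let $(f_t)_{t\in[0,1]}$ be a continuous path in $\mathrm{Diff}^\infty(M)$ with non-constant entropy, and let $0<\eta<\max_t h(f_t)$. For every sufficiently large $n$ the following hold.*

1. *There are at least $e^{\eta n}$ pairwise disjoint topological cascades of period at most $n$.*
2. *Suppose all periodic orbits of sufficiently large period contract area. Then each of these cascades contains, for each of its periods, a hyperbolic sink of that period. The sink continues with constant period, through a multiplier $-1$, to a flip saddle.*
3. *Suppose the family is smooth and its periodic orbit bifurcations are generic in the sense of [SY1]. Then at least $e^{\eta n}$ components of the space of nonflip orbits contain a cascade, in the sense of [SY1], of period at most $n$.*

Part 3 replaces all the endpoint hypotheses of Sander and Yorke by $h(f_0)\neq h(f_1)$. It also covers transitions between two chaotic maps.

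A path of embeddings of a closed disc into its interior extends to a path of diffeomorphisms of the sphere by adding a repelling point. For essential embeddings of an annulus one adds two repelling points. So Theorem A and parts 1 and 2 of Theorem B apply to the damped Duffing, pendulum, rotor and Ikeda families of [SY1], on every interval where their entropy is not constant.

Both theorems fail in dimension three (§7). We do not prove the full $C^r$ Palis conjecture, nor Tresser's conjecture on the set of periods at the onset of chaos.

### Method

Homoclinic points are ordered along the stable and unstable curves. Without tangencies they cannot pass one another, so they trap one another and all persist (§3). This works only while a given saddle remains hyperbolic, and the main task is to hand the information from one saddle to another. We do this using the growth rate of braids formed by homoclinic orbits, which cannot disappear in a $C^1$ limit (§4).

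Moving homoclinic points with the parameter is a real analogue of the holomorphic motions in [DL]. Detecting entropy by puncturing the surface is an idea used in [FH]. Topological crossings come from [BW]. The use of stable–unstable quadrilaterals and of a dynamical Sard lemma comes from [BCS].

## 2. Conventions and quoted results

For a hyperbolic saddle orbit $O$, put
$$X(O)=W^u(O)\cap W^s(O),\qquad H(O)=\overline{X(O)}.$$
A *homoclinic tangency* is a non-transverse point of some $X(O)$. We use three further terms.

- $O$ is *two-sided* if, at each of its points, each of the four stable and unstable branches contains a transverse point of $X(O)$.
- $O$ is *mixing* if $W^u(x)\cap W^s(y)\neq\emptyset$ for all $x,y\in O$.
- An *$O$-disc* is a closed disc whose boundary consists of finitely many arcs of $W^s(O)$ and $W^u(O)$, meeting transversally at the corners.

A *horseshoe* is a transitive, locally maximal hyperbolic Cantor set. For all but finitely many of its periodic points, the horseshoe accumulates on the point along all four branches. The orbits of these points are two-sided.

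We freely use uniformly hyperbolic theory: continuation, shadowing, Markov partitions and the inclination lemma [PT]. We also use the following four results.

**(K)** [K; BCS, §2] If $f$ is $C^{1+\alpha}$ and $\mu$ is ergodic with $h_\mu(f)>0$, then there are horseshoes homoclinically related to $\mu$ with entropy arbitrarily close to $h_\mu(f)$. Homoclinic relation is an equivalence relation, and two related horseshoes lie in a common horseshoe.

**(Q)** [BCS, §2] In the same setting, let $O$ be a saddle orbit related to $\mu$. Then $\mu$-almost every point lies in the interior of arbitrarily small $O$-discs with four sides.

Here is the reason for (Q). The local stable manifolds of a Pesin block are locally linearly ordered, and each has measure zero. Only countably many of them fail to be accumulated from both sides. The same holds for unstable manifolds. This gives small quadrilaterals around almost every point, and $W^s(O)$ and $W^u(O)$ approximate their sides in the $C^1$ topology.

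**(Y)** [Y, N2, K] Entropy is continuous on $\mathrm{Diff}^\infty(M)$. If $f$ and a compact arc $\gamma$ are $C^\infty$, then
$$\limsup_k \tfrac1k\log \operatorname{length}(f^k\gamma)\le h(f).$$

**(R)** [BCS, Proposition 5.4; BLY, Theorem D] Let $f_j\to f$ in $\mathrm{Diff}^\infty(M)$, with $h(f)>0$. Let $\mu_j$ be ergodic for $f_j$, with $h_{\mu_j}(f_j)\to h(f)$. After passing to a subsequence, there is an ergodic measure $\nu$ of maximal entropy for $f$ with the following property. If $O$ is a saddle orbit related to $\nu$, then $\mu_j$ is related to the continuation of $O$ for all large $j$.

Theorem A uses only (K) and (Q).

## 3. Homoclinic tangles without tangencies

**Lemma 1 (rigidity).** *Let $(g_t)_{t\in I}$ be a $C^1$-continuous family on an interval, without homoclinic tangencies. Let $O_t$ be a continuous family of two-sided saddle orbits, and fix $s\in I$.*

*(a) Each $x\in X(O_s)$ has a continuation $x_t\in X(O_t)$, continuous on all of $I$. The map $x\mapsto x_t$ is a bijection that commutes with the dynamics and preserves the order along every stable and unstable curve.*

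*(b) Given finitely many disjoint $O_s$-discs $D_i$, there is an isotopy $\Phi_t$ of $M$, with $\Phi_s=\mathrm{id}$, such that each $\Phi_t(D_i)$ is an $O_t$-disc. For $x\in X(O_s)$, we have $x_t\in\Phi_t(D_i)$ if and only if $x\in D_i$.*

*Proof.* (a) By the inclination lemma, every branch has infinite length. Parametrize the unstable and stable curves by signed arc length. This gives injective immersions $U_t,S_t:O_s\times\mathbb R\to M$, which depend continuously on $t$ in the $C^1$ topology on compact sets. The set
$$\mathcal Z=\{(t,a,b):U_t(a)=S_t(b)\}$$
is closed. By transversality, it is locally the graph of a continuous function of $t$.

Suppose two continuous sections of $\mathcal Z$ over an interval have the same $a$-coordinate at some time. By injectivity of $S_t$, they have the same $b$-coordinate at that time. Local uniqueness then makes them equal on the whole interval. The same holds with $a$ and $b$ exchanged. Thus distinct sections keep their order in both coordinates.

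Let a section $(a(t),b(t))$ be defined on $[s,\tau)$, with $\tau\in I$. We show that it extends to $\tau$. We may assume it does not represent a point of $O_t$.

The unstable branch containing $a(t)$ has a homoclinic point at time $\tau$. This point continues over an interval $I'$ that is a neighbourhood of $\tau$. All its iterates continue over the *same* interval $I'$. Fix $t'\in I'\cap[s,\tau)$, and choose an iterate that lies beyond $a(t')$ on the same branch at time $t'$. By order preservation it lies beyond $a(t)$ for all $t\in[t',\tau)$. So $a(t)$ stays bounded as $t\to\tau$. Likewise $b(t)$ stays bounded.

The section therefore accumulates on a point of $\mathcal Z$ over $\tau$, and the local graph through that point extends it. The same argument works to the left of $s$. Hence every point of $\mathcal Z$ lies on a unique section over $I$. Uniqueness gives bijectivity and commutation with the dynamics.

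(b) Continue the corners by (a), and take the arcs between the continued corners as sides. A stable side and an unstable side can meet only in $X(O_t)$. Whether a point of $X(O_t)$ lies on a given side, and whether two sides of the same type meet, depend only on the orders.

So the boundaries remain disjoint simple closed curves, and $x_t$ lies on one of them either for all $t$ or for no $t$. These curves move continuously, with $C^1$ sides and transverse corners. Their motion therefore extends to an ambient isotopy, which has the required properties. ∎

Excluding homoclinic tangencies does not exclude heteroclinic ones. We therefore need a notion weaker than transversality.

Two $C^1$ curves *cross* if, in some $C^1$ chart, they contain the graphs of two functions on a common compact interval whose difference takes both signs. This relation is symmetric, and includes transverse intersection.

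A $C^1$ curve that passes from one side of an arc to the other, within a tubular neighbourhood of that arc, crosses it. Indeed, the passage takes place either at a transverse point or along a point or interval of tangency. In the second case the curve is locally a graph over the arc.

**Lemma 2 (cf. [BW]).** *Suppose $\gamma$ crosses $W^s(y)$, where $y$ is a saddle of $g$. Let $\delta\subset W^u(y)$ be a compact arc and let $\varepsilon>0$. For all large multiples $k$ of the period of $y$, the curve $g^k\gamma$ contains an arc in the $\varepsilon$-neighbourhood of $\delta$ that joins the $\varepsilon$-neighbourhoods of its two ends.*

*Proof.* Take a small box about $y$ in which $W^u_{\rm loc}(y)$ and $W^s_{\rm loc}(y)$ are the horizontal and vertical axes. The return map uniformly expands distance to the vertical axis and contracts distance to the horizontal axis.

Some iterate of $\gamma$ contains an arc in the box with its ends on opposite sides of the vertical axis. Iterate this arc, cutting it at the vertical sides of the box so that its ends remain on opposite sides. Eventually the arcs join the two vertical sides, and they converge to the horizontal axis. Now apply a fixed number of further iterates and take a subarc. ∎

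Write $x\to y$ if $W^u(x)$ crosses $W^s(y)$. This relation is $g$-invariant. By Lemma 2 it is transitive.

**Lemma 3 (change of saddle).** *Let $g$ have no homoclinic tangency, and let $O$ be two-sided and mixing. Let $O'$ be a saddle orbit, possibly equal to $O$. Suppose $W^u(O)$ crosses $W^s(O')$ and $W^u(O')$ crosses $W^s(O)$. Then:*

- *$O'$ is mixing, and $H(O)\subset H(O')$;*
- *every neighbourhood of an $O$-disc $D$ contains an $O'$-disc whose interior contains $D$.*

*Proof.* We have $x\to y$ for all $x,y\in O$. By invariance and transitivity, the same holds for all $x,y\in O\cup O'$. Thus $O'$ is mixing.

Apply Lemma 2 to $g$ and to $g^{-1}$. Every compact arc of $W^u(O)$ or $W^s(O)$ is approximated, in the sense of that lemma, by arcs of $W^u(O')$ or $W^s(O')$ respectively. If two arcs meet transversally at an interior point, sufficiently good approximations meet near that point. This gives $H(O)\subset H(O')$.

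Let $A$ be a thin open annular collar just outside $D$. Since $O$ is two-sided, each compact arc of $W^u(O)$ or $W^s(O)$ is a $C^1$ limit, from either side, of arcs of the same manifold. Moving every side of $D$ slightly outwards therefore gives a polygon in $A$ that is essential in $A$ and has its sides in $W^u(O)\cup W^s(O)$.

Extend these sides slightly and approximate them by arcs of $W^u(O')\cup W^s(O')$. Consecutive arcs meet near the corners, so their union contains an essential loop in $A$. This union is a finite graph, because $O'$ has no tangency. It therefore contains an essential simple closed curve, which bounds the required disc. ∎

## 4. Braids

Let $\mathrm{Conf}_m$ be the space of ordered $m$-tuples of distinct points of $M$, where $m\geq2$. Diffeomorphisms act on it coordinatewise.

Let $H$ be a compact $g$-invariant set. Let $D=D_1\times\dots\times D_m$, where the $D_i$ are disjoint closed discs. Consider the tuples $x\in H^m\cap D$ with $g^kx\in D$. For two such tuples $x,y$, form a loop as follows: take the $g^k$-image of a path in $D$ from $x$ to $y$, and close it by a path in $D$.

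Call $x$ and $y$ *equivalent* if this loop is null-homotopic in $\mathrm{Conf}_m$. Since $D$ is simply connected, this is a well-defined equivalence relation. Enlarging the discs, while keeping them disjoint, does not affect whether two given tuples are equivalent. Let $b_k$ be the number of classes, and put
$$b(g,H,D)=\limsup_k \tfrac1k\log b_k .$$

The point of the next lemma is that the discs are allowed to degenerate.

**Lemma 4 (no collapse).** *Let $g_n\to g$ in $\mathrm{Diff}^1(M)$. Let $H_n$ be compact $g_n$-invariant sets converging to $K$ in the Hausdorff metric. Suppose that $b(g_n,H_n,D^n)\ge\log2$ for some products $D^n$ of $m$ disjoint discs, with $m$ fixed. Then $h(g|_K)>0$.*

*Proof.* Let $B$ be the compact space obtained from $M\times M$ by replacing the diagonal with the unit tangent bundle. A sequence of pairs of distinct points converges to a unit vector $v$ at $a$ if both points tend to $a$ and the direction from the first to the second tends to $v$.

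Every $C^1$ diffeomorphism induces a homeomorphism of $B$, and $C^1$ convergence gives uniform convergence on $B$. By recording all pairs of coordinates, embed $\mathrm{Conf}_m$ in $\widehat B=B^{\binom m2}$. Fix a metric $\hat d$ on $\widehat B$.

For nearby tuples, let $[x,y]$ be the coordinatewise shortest geodesic from $x$ to $y$.

*Claim.* If $\hat d(x,y)$ is small enough, then $[x,y]\subset\mathrm{Conf}_m$. Moreover, its $\hat d$-diameter tends to zero uniformly as $\hat d(x,y)\to0$.

It suffices to treat $m=2$. By compactness, we may let $x$ and $y$ converge to the same point of $B$. Off the diagonal the claim is clear. Suppose the limit is a unit vector $v$. In a chart, the geodesic $z(s)$ satisfies, uniformly in $s\in[0,1]$,
$$z_2(s)-z_1(s)=(1-s)(\mathrm{Id}+o(1))(x_2-x_1)+s(\mathrm{Id}+o(1))(y_2-y_1).$$
Both differences on the right have direction tending to $v$. So the left side is nonzero and has direction tending to $v$. This proves the claim.

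The maps $g_n$ are equicontinuous on $\widehat B$. Hence there is $\varepsilon>0$, independent of $n$, such that $\hat d(x,y)<\varepsilon$ implies that $g_n[x,y]$ and $[g_nx,g_ny]$ are homotopic in $\mathrm{Conf}_m$ with fixed ends. Indeed, both paths have small diameter, and we can interpolate between them by geodesics. By induction,
$$\hat d(g_n^ix,g_n^iy)<\varepsilon\ \ (0\le i<k)\quad\Longrightarrow\quad g_n^k[x,y]\simeq[g_n^kx,g_n^ky].\tag{1}$$

Fix a finite open cover $\mathcal U$ of $\widehat B$ by sets of diameter less than $\varepsilon$. For a compact $H\subset M$, let $B_H$ be the part of $B$ over $H\times H$, and put $\widehat B_H=(B_H)^{\binom m2}$. Let $N_k(n)$ be the least number of members of $\bigvee_{i<k}g_n^{-i}\mathcal U$ that cover $\widehat B_{H_n}$.

For fixed $n$, divide $D^n$ into finitely many pieces so small that $[x,y]$ is homotopic to a path in $D^n$ whenever $x$ and $y$ lie in one piece. By (1), two tuples are equivalent if they start in the same piece, end in the same piece, and lie in a common member of $\bigvee_{i<k}g_n^{-i}\mathcal U$. So $b_k\le c_nN_k(n)$, with $c_n$ independent of $k$.

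The sequence $N_k(n)$ is submultiplicative in $k$, and its growth rate is at least $\log 2$. Therefore
$$N_k(n)\ge2^k\qquad\text{for all }k\text{ and }n.$$

Fix $k$. Any collection of $\mathcal U$-words of length $k$ that covers $\widehat B_K$ for $g$ also covers $\widehat B_{H_n}$ for $g_n$ when $n$ is large. Such a collection therefore has at least $2^k$ words. Thus $g$ has positive entropy on $\widehat B_K$, and hence on $B_K$.

An ergodic measure on $B_K$ lives either off the diagonal or on the unit tangent bundle over $K$. In the first case its entropy is at most $2h(g|_K)$. In the second case the fibre maps are circle homeomorphisms and carry no entropy, so its entropy is at most $h(g|_K)$ by Bowen's inequality [Bo, Theorem 17]. Hence $h(g|_K)>0$. ∎

**Definition.** A two-sided mixing saddle orbit $O$ of $g$ is *$N$-rich* if the following hold.

- **(C1)** There are disjoint $O$-discs $E_1,\dots,E_N$ such that, for every finite word $w_0\dots w_k$ in $\{1,\dots,N\}$, some $x\in H(O)$ satisfies $g^ix\in E_{w_i}$ for $0\le i\le k$.
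- **(C2)** There is a product $D$ of $13$ disjoint $O$-discs with $b(g,H(O),D)\ge\log2$.

Condition (C1) implies $h(g)\ge\log N$.

**Lemma 5.** *If $f$ is $C^{1+\alpha}$ and $0\le\eta<h(f)$, then some iterate $g=f^\ell$ has an $N$-rich orbit with $N>e^{\ell\eta}$.*

*Proof.* **The horseshoe.** By (K) and a Markov partition, there are a rectangle $R$ and an iterate $g=f^\ell$ that maps more than $e^{\ell\eta}$ disjoint vertical strips $V_i\subset R$ hyperbolically onto horizontal strips of $R$. Let $\Lambda$ be the resulting invariant set, which is a full shift. Through each of its points pass a vertical stable leaf and a horizontal unstable leaf, both crossing $R$.

Let $V_{\mathsf l},V_{\mathsf r}$ be the leftmost and rightmost vertical strips. Let $gV_{\mathsf t},gV_{\mathsf b}$ be the top and bottom horizontal strips. Call all indices other than $\mathsf l,\mathsf r,\mathsf t,\mathsf b$ *inner*. Replacing $g$ by a large even power, we may assume that:

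- the number $N$ of inner indices exceeds $e^{\ell\eta}$;
- there are two inner indices, named $1$ and $2$, on whose strips $g$ preserves the upward direction.

Let $p$ be the fixed point in $V_1$, and let $O=\{p\}$. This orbit is two-sided and mixing, and $\Lambda\subset H(O)$. The leaves contained in $W^s(p)$ and $W^u(p)$ are dense among the vertical and horizontal leaves.

Choose four such leaves, in $V_{\mathsf l},V_{\mathsf r},gV_{\mathsf t},gV_{\mathsf b}$. They bound a rectangle $R'$. The $O$-discs $V_i\cap R'\cap g^{-1}R'$, for inner $i$, satisfy (C1).

**Punctures and half-planes.** Let $\Lambda_{12}\subset\Lambda$ consist of the points whose itineraries use only $1$ and $2$. Let $P$ be the union of the four orbits of period three with repeating words
$$1\mathsf l\mathsf t,\qquad 1\mathsf r\mathsf t,\qquad 2\mathsf l\mathsf t,\qquad 2\mathsf r\mathsf t.$$
The set $P$ has $12$ points and misses all leaves through $\Lambda_{12}$.

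For $i=1,2$, the two points of $P\cap V_i$ lie in $gV_{\mathsf t}$. They are on opposite sides of the family of vertical leaves through $\Lambda_{12}\cap V_i$. Join them by an arc $\sigma_i\subset V_i\cap gV_{\mathsf t}$ that meets each of these leaves exactly once, transversally.

Put $S=M\setminus P$. Its universal cover is a plane. The lifts of the open arcs $\sigma_1,\sigma_2$ are disjoint properly embedded lines, each of which separates this plane. Fix a lift $\tilde g$ of $g|_S$.

For $x\in\Lambda_{12}\cap V_i$, let $v(x)$ be the vertical segment from $x$ up to $\sigma_i$. Given a lift $\tilde x$, the lift of $v(x)$ starting at $\tilde x$ ends on a lift of $\sigma_i$. Let $T(\tilde x)$ be the open half-plane bounded by this line that does not contain $\tilde x$. These half-planes have two properties.

(i) $T(\tilde g\tilde x)\subset\tilde gT(\tilde x)$.

Indeed, $g\,v(x)$ is an initial part of $v(gx)$. The segment $v(gx)$ meets $g\sigma_i\subset gV_i$ only at the end of this part, and crosses it there. Also $g\sigma_i$ is disjoint from $\sigma_1\cup\sigma_2\subset gV_{\mathsf t}$. So the line $\partial T(\tilde g\tilde x)$ lies in $\tilde gT(\tilde x)$, while the line $\tilde g\,\partial T(\tilde x)$ lies outside $T(\tilde g\tilde x)$. This gives (i).

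(ii) Let $x\in\Lambda_{12}\cap V_1$ and $y\in\Lambda_{12}\cap V_2$ lie on one horizontal leaf. If $\tilde x$ and $\tilde y$ lie on one lift of that leaf, then $T(\tilde x)\cap T(\tilde y)=\emptyset$.

Indeed, $v(x)$, $v(y)$ and the horizontal segment between $x$ and $y$ form a path from $\sigma_1$ to $\sigma_2$ whose interior misses both arcs. So each of the two boundary lines lies outside the other half-plane. This gives (ii).

**Counting.** Every periodic point of $\Lambda$ whose itinerary contains an inner symbol is accumulated from both sides by vertical leaves and by horizontal leaves. It therefore has arbitrarily small $O$-discs as neighbourhoods. Choose disjoint such discs $D_1$ around $p$ and $D_2,\dots,D_{13}$ around the points of $P$.

Fix a large $L$, and let $k>2L$ be a multiple of $3$. Consider the $2^{k-2L}$ points of $\Lambda_{12}$ whose symbols equal $1$ at all times outside $[L,k-L)$. They lie on a horizontal segment through $p$ inside $D_1$. Their $g^k$-images lie on a vertical segment through $p$ inside $D_1$.

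Let $x\ne y$ be two of these points, and let $j$ be the first time at which their symbols differ. Lift the horizontal segment from $x$ to $y$. Its image under $g^j$ is again a horizontal segment, so (ii) gives $T(\tilde g^j\tilde x)\cap T(\tilde g^j\tilde y)=\emptyset$. Then (i) gives
$$T(\tilde g^k\tilde x)\cap T(\tilde g^k\tilde y)=\emptyset .$$
Hence $\tilde g^k\tilde x$ and $\tilde g^k\tilde y$ lie on different lifts of the vertical leaf of $p$. The $g^k$-image of the segment, closed up in $D_1$, is therefore essential in $S$.

Finally, $S$ is the fibre of the fibration $\mathrm{Conf}_{13}\to\mathrm{Conf}_{12}$. In any fibration, the kernel of the map from the fundamental group of the fibre to that of the total space is central. Since $\pi_1(S)$ is free and non-abelian, this kernel is trivial.

So the tuples $(x,P)$ and $(y,P)$ are inequivalent. Thus $b_k\ge2^{k-2L}$, and (C2) holds. ∎

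## 5. Proof of Theorem A

**Lemma 6.** *(a) In the setting of Lemma 3, if $O$ is $N$-rich and $O'$ is two-sided, then $O'$ is $N$-rich.*

*(b) In the setting of Lemma 1, if $O_s$ is $N$-rich, then every $O_t$ is $N$-rich.*

*Proof.* (a) Use Lemma 3 to enlarge the discs in (C1) and (C2) to $O'$-discs, keeping each family disjoint. Since $H(O)\subset H(O')$, both conditions persist.

(b) First enlarge the discs in this way with $O'=O_s$. The orbit segments that witness (C1) and (C2) now meet the discs in their interiors at the relevant times. Each segment can therefore be replaced by a nearby one made of points of $X(O_s)$, with the same itinerary or the same equivalence class.

Move these points and discs by Lemma 1, treating the two families of discs separately. Itineraries are preserved, so (C1) persists. The loop that decides whether two tuples are equivalent can be chosen to vary continuously with $t$ in $\mathrm{Conf}_{13}$. Inequivalent tuples thus remain inequivalent, so (C2) persists. Mixing persists by Lemma 1(a). ∎

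*Proof of Theorem A.* Suppose no $f_t$ has a homoclinic tangency. By symmetry it suffices to show that $h(f_1)>\eta$ whenever $0\le\eta<h(f_0)$.

Take $\ell$ and $N$ from Lemma 5 for $f_0$, and put $g_t=f_t^\ell$. These maps have no homoclinic tangency either. Let
$$\mathcal T=\{t\in[0,1]: g_t\text{ has an }N\text{-rich orbit}\}.$$
Then $0\in\mathcal T$. A two-sided saddle orbit persists and remains two-sided for nearby parameters. So $\mathcal T$ is open, by Lemma 6(b).

We show that $\mathcal T$ is closed. Let $t_n\to\tau$, and let $O_n$ be $N$-rich for $g_{t_n}$. Pass to a subsequence so that $H(O_n)\to K$. By Lemma 4, the set $K$ carries an ergodic $g_\tau$-invariant measure of positive entropy.

By (K) and (Q), there are a two-sided saddle orbit $O^*$ of $g_\tau$ and an $O^*$-disc $Q$ such that
$$K\cap\operatorname{int}Q\neq\emptyset,\qquad g_\tau(Q)\cap Q=\emptyset .$$
For the second property, take $Q$ small around a point that is not fixed. On an interval $I$ that is a neighbourhood of $\tau$, these objects have continuations $O^*_t$ and $Q_t$, with $O_t^*$ two-sided and $g_t(Q_t)\cap Q_t=\emptyset$.

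Fix $n$ so large that $t_n\in I$ and $H(O_n)$ meets $\operatorname{int}Q_{t_n}$. By invariance, $H(O_n)$ also meets the complement of $Q_{t_n}$. We claim that $O^*_{t_n}$ is $N$-rich. This is clear if $O^*_{t_n}=O_n$, so assume they are different.

Take $p\in O_n$. Since $O_n$ is mixing, the inclination lemma shows that $H(O_n)$ lies in the closure of $W^u(p)$ and in the closure of $W^s(p)$. So each of these two curves has points both inside and outside $Q_{t_n}$.

The curve $W^u(p)$ cannot meet the unstable sides of $Q_{t_n}$, because they belong to a different orbit. It therefore crosses a stable side. Likewise $W^s(p)$ crosses an unstable side. Lemma 6(a) now proves the claim.

By Lemma 6(b) on $I$, the orbit $O^*_\tau$ is $N$-rich. So $\tau\in\mathcal T$.

Hence $\mathcal T=[0,1]$, and $h(f_1)\ge\ell^{-1}\log N>\eta$. ∎

## 6. Proof of Theorem B

We construct exponentially many isolated invariant sets that are empty at one parameter and hyperbolic at another. We first need a case of the dynamical Sard lemma of [BCS].

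**Lemma 7.** *Let $\Lambda$ be a horseshoe of a $C^\infty$ diffeomorphism, and let $z\in\Lambda$. Let $\beta^\zeta\subset W^s(\zeta)$ be a continuous family of compact arcs through $\zeta$, for $\zeta\in\Lambda\cap W^u_{\rm loc}(z)$ near $z$. For any compact $C^\infty$ arc $\gamma$, the set of $\zeta$ for which $\beta^\zeta$ is transverse to $\gamma$ is open and dense.*

*Proof.* Openness is clear. The stable lamination extends locally to a foliation with $C^1$ tangent line field [PT, Appendix 1]. Let $\xi$ be a $C^1$ submersion near $\beta^z$ that is constant on leaves. Let $\mathcal S$ be the set of $s$ for which $\gamma$ is tangent at $\gamma(s)$ to some $\beta^\zeta$.

Suppose the contact at $s_0\in\mathcal S$ has finite order. Then, for some $k\ge2$, the distance from $\gamma(s)$ to that leaf is comparable to $|s-s_0|^k$, while the angle with that leaf is comparable to $|s-s_0|^{k-1}$. The line field is Lipschitz, so $s_0$ is isolated in $\mathcal S$. There are only countably many such points.

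At every other $s_0\in\mathcal S$, we have $|\xi\gamma(s)-\xi\gamma(s_0)|=O(|s-s_0|^k)$ for all $k$. Thus $\xi\gamma(\mathcal S)$ has Hausdorff dimension zero. Every nonempty open subset of $\Lambda\cap W^u_{\rm loc}(z)$ has positive dimension, which gives density. ∎

### Step 1. Choice of a parameter interval

Choose $\eta'$ with
$$\max\{\eta,\min_t h(f_t)\}<\eta'<\max_t h(f_t).$$
Let $t_0$ be a boundary point of $\{t:h(f_t)>\eta'\}$. By (Y), $h(f_{t_0})=\eta'>0$. There are parameters tending to $t_0$ that carry ergodic measures of entropy greater than $\eta'$, and these entropies tend to $\eta'$.

Apply (R) to these measures. By (K), choose a horseshoe $\Lambda$ of $f_{t_0}$ that is related to the resulting measure $\nu$ and has entropy $h(\Lambda)>\eta$. Take one of the above parameters $t_1$ close enough to $t_0$, and let $J$ be the closed interval between $t_0$ and $t_1$. By (R) and (K):

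- $\Lambda$ has a continuation $\Lambda_t$ for $t\in J$;
- $\Lambda_{t_1}$ lies in a horseshoe $\Lambda'$ of $f_{t_1}$ with $h(\Lambda')>h(f_{t_0})$.

Continuation preserves the order of the points of $\Lambda$ along leaves. A stable or unstable arc with ends in $\Lambda$ therefore continues over $J$.

Choose a periodic point $q\in\Lambda$ on which $\Lambda$ accumulates along all four branches. Let $O$ be its orbit and $\kappa$ its period. From now on, write $f(t,x)=(t,f_tx)$. Subscripts $t$ denote continuations, or slices of subsets of $J\times M$.

### Step 2. Homoclinic points are born in $J$

Choose $z\in\Lambda\cap W^u(q)\cap W^s(q)$ with $z\ne q$. Choose the following arcs:

- a short unstable arc $\alpha$ around $z$, disjoint from its iterates, with ends in $\Lambda\setminus W^s(O)$;
- short disjoint stable arcs $\beta$ and $\beta'$ around $z$ and $f^\kappa z$, with ends in $\Lambda\setminus W^u(O)$.

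These properties persist over $J$. In particular, an intersection of $f_t^k\alpha_t$ with $\beta_t$ or $\beta'_t$ never occurs at an endpoint of either arc.

An *alternating sequence* is a monotone sequence of points of $\alpha_t$ whose $f_t^k$-images lie alternately in $\beta_t$ and $\beta'_t$. Fix $h'$ with $h(f_{t_0})<h'<h(\Lambda')$.

At $t_1$, let $\Delta$ be a small unstable arc around $q_{t_1}$. For some multiple $k_0$ of $\kappa$, the arc $f^{k_0}\Delta$ meets both $\beta_{t_1}$ and $\beta'_{t_1}$ at transverse interior points. The same is true for every arc $C^1$-close to $\Delta$. By a Markov partition of $\Lambda'$, for all large multiples $k$ of $\kappa$ the arc $f^{k-k_0}\alpha_{t_1}$ contains at least $e^{h'k}$ disjoint such arcs. So at $t_1$ there is an alternating sequence of at least $e^{h'k}$ transverse intersections.

At $t_0$, let $d_0>0$ be the distance between $\beta$ and $\beta'$. By (Y), we can fix $k$ as above with
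$$\operatorname{length}(f_{t_0}^k\alpha)<(e^{h'k}-1)\,d_0/2.\tag{2}$$

Now replace $\beta$ and $\beta'$ by nearby stable arcs, sliding their ends along local unstable leaves by the product structure of $\Lambda$. By Lemma 7 and the density of $W^s(q)$ among nearby leaves, we may take the new arcs in $W^s(q)$ and transverse to $f^k\alpha$ at $t_1$.

If the change is small, the arcs remain disjoint over $J$, the alternating sequence at $t_1$ persists, and their distance at $t_0$ is at least $d_0/2$. By (2), there is no equally long alternating sequence at $t_0$.

Put
$$Z=\{(t,x):t\in J,\ x\in\alpha_t,\ f_t^kx\in\beta_t\},$$
and define $Z'$ in the same way using $\beta'$. Parametrizing the arcs $\alpha_t$, regard $Z$ and $Z'$ as disjoint compact subsets of the square $J\times[0,1]$.

Two disjoint continua that join the same pair of opposite sides of a square meet these two sides in the same order. So if every component of $Z$ and of $Z'$ that meets $\{t=t_1\}$ also met $\{t=t_0\}$, the alternating sequence at $t_1$ would give one of the same length at $t_0$. This is impossible.

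Hence some component, say of $Z$, meets $\{t=t_1\}$ but not $\{t=t_0\}$. By compactness it lies in a set $C$ that is open and closed in $Z$ and satisfies:

> $C_{t_0}=\emptyset$, and $C_{t_1}$ is a nonempty finite set of transverse homoclinic points.

Let $\Lambda_J=\{(t,x):t\in J,\ x\in\Lambda_t\}$. A point of $Z\cap\Lambda_J$ continues inside $Z$ over all of $J$, so $C\cap\Lambda_J=\emptyset$. Also $C$ is disjoint from its iterates, and these converge uniformly to the orbit of $q$. Thus
$$\Gamma=\Lambda_J\cup\bigcup_{i\ne0}f^iC$$
is compact and disjoint from $C$.

### Step 3. Exponentially many isolated sets

Choose $\rho>0$ small enough that the following holds uniformly on $J$.

> $(*)$ For each $\delta>0$ there is $L_0$ such that, if $y\in\Lambda_t$, $x\in M$ and $d(f_t^ix,f_t^iy)\le\rho$ for $|i|\le L_0$, then $d(x,y)<\delta$.

Let $W^s_\rho(q_t)$ be the set of points whose forward orbit stays within $\rho$ of the orbit of $q_t$, at corresponding times. Define $W^u_\rho(q_t)$ using backward orbits. For small $\rho$ these are compact subsets of the local stable and unstable arcs.

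Replace $C$ by $f^{-k_1}C$ and $k$ by $k+2k_1$, where $k_1$ is a large multiple of $\kappa$. Redefine $\Gamma$ accordingly. Then
$$C_t\subset W^u_{\rho/8}(q_t),\qquad f_t^kC_t\subset W^s_{\rho/8}(q_t).$$
No endpoints of the arcs occur in $C$, so $C$ is open and closed in
$$Z^\rho=\{(t,x):x\in W^u_\rho(q_t),\ f_t^kx\in W^s_\rho(q_t)\}.$$
Choose a compact neighbourhood $W$ of $C$ in $J\times M$ with $W\cap Z^\rho=C$ and $W_{t_0}=\emptyset$.

Let $L$ be large, and let $m>2L$ be a multiple of $\kappa$. Call $y\in\Lambda$ *admissible* if
$$d(f_t^iy_t,f_t^iq_t)\le\rho/8\quad\text{for all }t\in J\text{ and all integers }i\notin(L,m-L).$$
For fixed $L$, a Markov partition shows that the number of admissible points grows with $m$ at exponential rate at least $h(\Lambda)$.

Put $n=k+m$. For admissible $y$, define
$$A_y=\{(t,x)\in W: d(f_t^{k+i}x,f_t^iy_t)\le\rho/2\text{ for }0\le i\le m\},\qquad \Sigma_y=\bigcap_{j\in\mathbb Z}f^{-jn}A_y .$$
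By $(*)$, the orbits of two distinct admissible points are more than $\rho$ apart at some time, which must lie in $(L,m-L)$. So the sets $A_y$ are pairwise disjoint.

**Lemma 8.** *If $L$ is large enough, then for all such $m$ and $y$:*

*(a) $\Sigma_y$ lies in the interior of $A_y$ in $J\times M$, and is empty over $t_0$.*

*(b) The sets $f^i\Sigma_y$, for $0\le i<n$ and admissible $y$, are pairwise disjoint.*

*(c) Over $t_1$, the set $\Sigma_y$ contains a fixed point of $f^n$, and all its periodic points are hyperbolic saddles.*

*Proof.* Let $(t,x)\in\Sigma_y$. The orbit of $x$ stays within $\rho$ of that of $q_t$ for $L$ backward steps. The orbit of $f_t^kx$ does so for $L$ forward steps. By compactness, $\Sigma_y$ lies in an arbitrarily small neighbourhood of $W\cap Z^\rho=C$ when $L$ is large, uniformly in $m$ and $y$.

Fix a small $\delta<\rho/2$ and take $L_0$ from $(*)$. For $L_0\le i\le m-L_0$, we have $d(f_t^{k+i}x,f_t^iy_t)<\delta$.

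For $0\le i\le L_0$ and large $L$, the point $f^{k+i}(t,x)$ is close to $f^{k+i}C$. So $f_t^{k+i}x$ is within $\rho/4$ of $f_t^iq_t$, and hence within $3\rho/8$ of $f_t^iy_t$. For $m-L_0\le i\le m$, apply the same argument backwards from $f^n(t,x)\in\Sigma_y$. All the inequalities defining $A_y$ are therefore strict, which proves (a).

These estimates also show that, for large $L$, the points $f^i(t,x)$ with $0<i<n$ lie in an arbitrarily small neighbourhood of $\Gamma$. Since $\Gamma\cap C=\emptyset$ and the $A_y$ are disjoint, (b) follows.

The set $(\Gamma\cup C)_{t_1}$ consists of a horseshoe and finitely many transverse homoclinic orbits, so it is hyperbolic. Every periodic orbit in a small neighbourhood of it is a saddle.

Finally, take $c\in C_{t_1}$ and put $L'=\lfloor L/2\rfloor$. Form the pseudo-orbit of period $n$ equal to
$$f_{t_1}^ic\quad(-L'\le i\le k+L'),\qquad f_{t_1}^{\,i-k}y_{t_1}\quad(k+L'<i<n-L').$$
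It lies in $(\Gamma\cup C)_{t_1}$. By $(*)$, its two jumps tend to zero as $L\to\infty$. At time $k+i$, for $0\le i\le m$, it is within $\rho/4$ of $f_{t_1}^iy_{t_1}$. For large $L$, shadowing therefore gives a fixed point of $f^n$ in $\Sigma_y$. This proves (c). ∎

Fix such an $L$. The integers $n=k+m$ fill the tail of an arithmetic progression, and $h(\Lambda)>\eta$. So for every large $n'$ we can choose $n\le n'$ with at least $2e^{\eta n'}$ admissible points. It remains to find a cascade for each admissible $y$.

### Step 4. The cascades

We use the fixed point index, following [YA] and [F]. Put $F=f^n$ and
$$P_j=\Sigma_y\cap\operatorname{Fix}(F^{2^j}).$$
By Lemma 8, $P_j$ is compact and open in $\operatorname{Fix}(F^{2^j})\subset J\times M$. It is empty over $t_0$ and finite over $t_1$. By Lemma 8(b), a point of $\Sigma_y$ with $F$-period $2^i$ has $f$-period $2^in$.

*Proof of part 1.* Fix $x_0\in P_0$ over $t_1$, and let $Y_j$ be its connected component in $P_j$. Choose an open and closed subset of $P_j$ that contains $Y_j$ and has the same slice over $t_1$. This subset is empty over $t_0$, so homotopy invariance of the fixed point index gives
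$$\sum_{x\in (Y_j)_{t_1}}\operatorname{ind}\bigl(F_{t_1}^{2^j},x\bigr)=0 .$$

A saddle has index $-1$ if its unstable multiplier is positive, and index $+1$ otherwise. So $Y_0$ contains both a flip saddle and a nonflip saddle over $t_1$.

For $j\ge1$, every point in the sum with $F$-period less than $2^j$ has positive multipliers under $F^{2^j}$, and so has index $-1$. The point $x_0$ is one of them. Hence $Y_j$ contains a flip saddle over $t_1$ of $F$-period exactly $2^j$.

The images of $Y_0\subset Y_1\subset\cdots$ in the space of orbits form a topological cascade of period $n$. Different $y$ give disjoint cascades, by Lemma 8(b).

*Proof of part 2.* Take the flip saddle of $F$-period $2^j$ just found. Continue it from $t_1$ towards $t_0$, as a fixed point of $F^{2^j}$, for as long as $1$ is not a multiplier.

The continuation stays in $Y_j$, because $P_j$ is open and closed in the fixed point set. Its period is constant, by the uniqueness statement of the implicit function theorem. It cannot reach $t_0$. So it ends at a parameter where all its accumulation points have a multiplier $1$.

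Let $\chi$ be the characteristic polynomial of $DF_t^{2^j}$ along the continuation, and let $\theta$ be the determinant. By hypothesis and compactness, $|\theta|$ is bounded by a constant less than $1$.

At $t_1$ we have $\chi(1)>0$ and $\chi(-1)<0$. The value $\chi(1)$ stays positive and tends to $0$ at the end of the continuation. Since
$$\chi(1)+\chi(-1)=2(1+\theta),$$
the value $\chi(-1)$ passes through zero and is positive near the end. There $\chi(\pm1)>0$ and $|\theta|<1$, so the orbit is a hyperbolic sink.

*Proof of part 3.* We use two results of [SY1] on generic families.

- Each component of the space of nonflip orbits is a one-manifold, along which the period is locally bounded. It has an orientation along which $t$ moves in the same direction at all hyperbolic saddles (Theorem 1 and Proposition 2 there).
- A bounded end of a component contains a cascade, whose period is the least period in the component (Proposition 3 there).

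Start at a nonflip saddle of $P_0$ over $t_1$, and follow its component in the direction that enters $J$. While $t\in J$, the condition that the orbit meets $\Sigma_y$ is closed. It is also open, by Lemma 8(a) and the local bound on periods. So the path stays among the orbits that meet $\Sigma_y$.

The path cannot reach $t_0$, where $\Sigma_y$ is empty. It cannot return to $t_1$: by Lemma 8(c) it would arrive at a saddle, with $t$ moving in the opposite direction. So the path is a bounded end of its component, and that component contains a cascade of period at most $n$.

Different $y$ give different ends, and a component has at most two ends. This gives the stated count and completes the proof of Theorem B. ∎

## 7. Dimension two is necessary

Let $\varphi_t$, for small $|t|$, be orientation-preserving circle diffeomorphisms with one attracting and one repelling fixed point for $t<0$. Suppose they undergo a saddle-node bifurcation at a third point $z_0$ when $t=0$.

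Let $(G_z)_{z\in S^1}$ be a smooth loop of diffeomorphisms of $S^2$. Choose it to equal a north–south map near the first two fixed points, and Smale's structurally stable horseshoe diffeomorphism near $z_0$. On $S^2\times S^1$, put
$$f_t(x,z)=(G_z(x),\varphi_t(z)).$$

For $t<0$ the nonwandering set consists of four fixed points. For $t>0$ the entropy is $\log2$.

Every homoclinic orbit of a hyperbolic periodic orbit lies in one fibre and is transverse. Every periodic orbit has two multipliers off the unit circle and a third that is positive. So this family creates chaos with no homoclinic tangency and no period doubling.

## References

[BCS] J. Buzzi, S. Crovisier, O. Sarig, *Measures of maximal entropy for surface diffeomorphisms*, Ann. of Math. 195 (2022); arXiv:1811.02240.

[BLY] J. Buzzi, C. Luo, D. Yang, *Continuity properties of ergodic measures of maximal entropy for $C^r$ surface diffeomorphisms*, arXiv:2412.19658.

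[Bo] R. Bowen, *Entropy for group endomorphisms and homogeneous spaces*, Trans. AMS 153 (1971).

[BS] E. Bedford, J. Smillie, *Real polynomial diffeomorphisms with maximal entropy: tangencies*, Ann. of Math. 160 (2004).

[BT] M. Bronzi, A. Tahzibi, *Homoclinic tangency and variation of entropy*, arXiv:1011.2465.

[BW] K. Burns, H. Weiss, *A geometric criterion for positive topological entropy*, Comm. Math. Phys. 172 (1995).

[CPT] S. Crovisier, E. Pujals, C. Tresser, *Mildly dissipative diffeomorphisms of the disk with zero entropy*, arXiv:2005.14278.

[DL] R. Dujardin, M. Lyubich, *Stability and bifurcations for dissipative polynomial automorphisms of $\mathbb C^2$*, Invent. Math. 200 (2015).

[F] J. Franks, *Period doubling and the Lefschetz formula*, Trans. AMS 287 (1985).

[FH] J. Franks, M. Handel, *Entropy and exponential growth of $\pi_1$ in dimension two*, Proc. AMS 102 (1988).

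[K] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980); A. Katok, L. Mendoza, Supplement to A. Katok, B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge, 1995.

[MV] L. Mora, M. Viana, *Abundance of strange attractors*, Acta Math. 171 (1993).

[N1] S. Newhouse, *The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms*, Publ. Math. IHÉS 50 (1979).

[N2] S. Newhouse, *Continuity properties of entropy*, Ann. of Math. 129 (1989).

[PS1] E. Pujals, M. Sambarino, *Homoclinic tangencies and hyperbolicity for surface diffeomorphisms*, Ann. of Math. 151 (2000).

[PS2] E. Pujals, M. Sambarino, *On homoclinic tangencies, hyperbolicity, creation of homoclinic orbits and variation of entropy*, Nonlinearity 13 (2000).

[PT] J. Palis, F. Takens, *Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations*, Cambridge, 1993.

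[R] C. Robinson, *Bifurcation to infinitely many sinks*, Comm. Math. Phys. 90 (1983).

[SY1] E. Sander, J. A. Yorke, *Period-doubling cascades galore*, arXiv:0903.3613.

[SY2] E. Sander, J. A. Yorke, *Connecting period-doubling cascades to chaos*, arXiv:1002.3363.

[Y] Y. Yomdin, *Volume growth and entropy*, Israel J. Math. 57 (1987).

[YA] J. A. Yorke, K. T. Alligood, *Cascades of period-doubling bifurcations: a prerequisite for horseshoes*, Bull. AMS 9 (1983).
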